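\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\heis}{\mathbb{H}^1}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{On the non-uniqueness of finite energy solutions for the cubic Schrödinger equation on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that finite energy solutions of the cubic Schrödinger equation on the Heisenberg group $\heis$ are not unique, for both signs of the nonlinearity and without forcing. Arbitrarily small initial data can give rise to a continuum of solutions, which are continuous in time with values in $H^\nu(\heis)$ for every $\nu<2$ and conserve mass, momentum and energy. The range is optimal, since uniqueness holds in $H^2(\heis)$. The data contain an infinite chain of unstable pairs of traveling waves at shrinking scales, in which the splitting of each pair causes the splitting of the next larger one.
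\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $\cL\geq0$ be the sub-Laplacian on $\heis$. We study the Cauchy problem
\begin{equation}\label{eq:H}
i\partial_tu+\cL u=\mu|u|^2u,\qquad u(t=0)=u_0,\qquad (t,z,s)\in\R\times\heis,
\end{equation}
which is focusing for $\mu=1$ and defocusing for $\mu=-1$. With $D=-i\partial_s$, the mass, momentum and energy are
\begin{equation}\label{eq:laws}
\|u\|_{L^2}^2,\qquad (Du,u)_{L^2},\qquad \frac12\|u\|_{\dot H^1}^2-\frac\mu4\|u\|_{L^4}^4 .
\end{equation}

Bahouri, Gérard and Xu \cite{BGX} observed that the linear flow has no dispersion. As a result, the equation is locally well-posed in $H^\nu$ for $\nu>2$, but the flow map cannot be smooth for $\nu<2$ (see \cite{BGT,GG}). The conservation laws only reach $\nu=1$. They allow one to construct weak solutions by compactness, and leave open whether these are determined by their data.

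This question is raised by Gassot in \cite{Ga2}. She constructs weak solutions that remain close to the traveling waves of \cite{Ga1}, and her stability theorems are conditional because uniqueness in the energy space is not known. Gassot and Latocca \cite{GL} state the problem for all exponents below $2$. For the related Grushin equation with random data, they obtain uniqueness in an affine space of smoother perturbations of the linear solution.

We give a negative answer. It persists under the usual selection criteria: strong continuity in time, exact conservation laws, and approximation by smooth solutions.

\subsection{Main results}

A function on $\heis=\C\times\R$ is \emph{$m$-equivariant} if $u(e^{i\vartheta}z,s)=e^{im\vartheta}u(z,s)$ for all $\vartheta$. The equation preserves this symmetry. Solutions are understood in the sense of distributions, and $H^\infty=\bigcap_\nu H^\nu$.

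\begin{thm}[Non-uniqueness below $H^2$]\label{thm:main}
Let $\mu=\pm1$ and let $m$ be a sufficiently large integer. For every $m$-equivariant $g\in H^\infty(\heis)$ there is $T>0$ with the following property. For all $\nu_0<2$ and $\kappa>0$, there is an $m$-equivariant $u_0\in\bigcap_{\nu<2}H^\nu(\heis)$ with $\|u_0-g\|_{H^{\nu_0}}\leq\kappa$ for which \eqref{eq:H} has a continuum of distinct solutions
\[
u\in\bigcap_{\nu<2}\mathcal C([0,T],H^\nu(\heis)).
\]
Moreover:
\begin{itemize}
\item all of them conserve the three quantities \eqref{eq:laws};
\item each one is a limit in distributions of smooth solutions on $[0,T]$, whose initial data converge to $u_0$ in $H^\nu$ for all $\nu<2$;
\item two of them differ at every time $t\in(0,T]$.
\end{itemize}
When $g=0$, the time $T$ can be chosen arbitrarily.
\end{thm}

A classical argument, given in the appendix, shows that the range of exponents cannot be enlarged.

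\begin{prop}\label{prop:uniq}
Equation \eqref{eq:H} has at most one solution in $L^\infty([0,T],H^2(\heis))$.
\end{prop}

Thus, for $\nu\geq1$, uniqueness holds in $\mathcal C([0,T],H^\nu)$ if and only if $\nu\geq2$. Theorem \ref{thm:main} also shows that the smooth flow has no continuous extension to a neighborhood of $0$ in $H^\nu$, $\nu<2$, even as a map into distributions.

Our solutions have radial modulus but are not radial. We do not decide uniqueness inside the radial class $m=0$, which contains the traveling waves of \cite{Ga1,Ga2}. The theorem does apply to the operator $-\frac14\Delta_z-|z|^2\partial_s^2$ written in those papers. Indeed, on $m$-equivariant functions it equals $\cL+mD$, and the last term is removed by passing to a moving frame.

Let us describe the proof. On the lowest Landau level, \eqref{eq:H} is close to the limiting equation $i\partial_tu=\Pi(|u|^2u)$, where $\Pi$ is a weighted Bergman projector. This equation has explicit traveling waves. We place a narrow wave inside a wide one with the same speed. Their relative position then behaves like a particle at the top of a potential hill, so the pair is exponentially unstable. The instability only affects finitely many parameters, and after splitting the two waves travel undisturbed. This is why we keep control of strong norms long after the instability has saturated.

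The initial data contain infinitely many such pairs, with sizes tending to $0$ and growth rates tending to infinity. We tune one parameter per pair so that none of them splits. While a pair remains bound, the phase of its wide component drifts. Splitting stops this drift and therefore changes the far field of the pair. The change is tiny, but it makes the next larger pair split. The successive delays are summable, so that an arbitrarily small perturbation of a remote pair reaches the first one within a fixed time.

\subsection{Comparison with other equations}

For the cubic Schrödinger equation on $\R^4$, which has the same scaling, Strichartz estimates give uniqueness in $\mathcal C([0,T],\dot H^1)$ \cite{TV}. The cubic Szeg\H{o} equation has no dispersion, but its energy space is at the threshold of the embedding into $L^\infty$, and uniqueness holds there \cite{GG}. For the periodic cubic Schrödinger equation, non-uniqueness was obtained by Christ \cite{Ch} and by Peng \cite{Pe} for singular solutions of infinite energy.

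In fluid mechanics, the idea that uncertainty can reach large scales from arbitrarily small ones in finite time goes back to Lorenz \cite{Lo}. Vishik \cite{Vi} and Albritton, Brué and Colombo \cite{ABC} derived non-uniqueness from an instability, for forced equations. Cascades through lacunary frequencies were used for the Navier--Stokes equations by Coiculescu and Palasek \cite{CP} and by Cheskidov, Dai and Palasek \cite{CDP}. In the last two works, viscosity damps each scale after it has acted. Here every scale persists on the whole time interval.

Several of our tools come from elsewhere. The limiting equation and its Bergman space formulation appear for $m=0$ in \cite{Ga1,Ga2}. Our traveling waves are the extremals of an inequality of Burbea \cite{Bu}. We use modulation theory \cite{We}, a Lyapunov functional with a variable speed in the spirit of \cite{MMT}, and a topological choice of unstable parameters as in \cite{CMM}. Two interacting waves of different sizes were studied for the half-wave equation in \cite{GLPR}.

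Section \ref{sec:notation} fixes the setting. Section \ref{sec:pair} treats one pair in the limiting equation with a small force, and Section \ref{sec:chain} assembles the chain.

\section{Notation}\label{sec:notation}

We write $\cN(u)=|u|^2u$ and $\cN'(u)v=2|u|^2v+u^2\bar v$. The $L^2$ product $(\cdot,\cdot)$ is linear in its first argument, and $\|\cdot\|_p$ is the $L^p$ norm. Constants, including those implied by $\lesssim$, may depend on $m$.

\subsection{The Heisenberg group}

For $z=z_1+iz_2=|z|e^{i\vartheta}$, let $Z_1=\partial_{z_1}+2z_2\partial_s$ and $Z_2=\partial_{z_2}-2z_1\partial_s$. Then
\[
\cL=-\tfrac14(Z_1^2+Z_2^2)=-\tfrac14\Delta_z-|z|^2\partial_s^2+\partial_\vartheta\partial_s .
\]
The spaces $H^\nu$ and $\dot H^\nu$ are defined by $(1+\cL)^{\nu/2}$ and $\cL^{\nu/2}$. We use the following facts from \cite{Fo}: $\dot H^\nu\subset L^p$ when $\frac1p=\frac12-\frac\nu4\in(0,\frac12]$; $Z_j$ maps $H^\nu$ to $H^{\nu-1}$ for $\nu\geq1$; and functions in $H^3$ are bounded and $\frac12$-Hölder for the homogeneous distance. In particular,
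\begin{equation}\label{eq:N}
\|\cN(u)\|_{H^1}\lesssim\|u\|_6^3+\|u\|_{12}^2\sum_j\|Z_ju\|_3\lesssim\|u\|_{H^{5/3}}^3 .
\end{equation}
We also have $\|\cN(u)\|_{H^\nu}\lesssim\|u\|_\infty^2\|u\|_{H^\nu}$ for $\nu\geq0$ \cite{CRT}. Hence data in $H^\infty$ generate unique local smooth solutions, which depend continuously on the data and extend as long as they are bounded.

\subsection{Equivariant functions}

We identify the $m$-equivariant function $e^{im\vartheta}u(s+i|z|^2)$ with the function $u$ of $\zeta=s+iy$ in the upper half-plane $\C_+$. The measure becomes a multiple of $ds\,dy$, whose normalization is fixed in part \ref{sub:waves}.

After a Fourier transform in $s$, the operator $\cL$ is a harmonic oscillator with eigenvalues $(2j+m+1)|\sigma|-m\sigma$, $j\geq0$. Let $\Pi$ be the orthogonal projector onto the level $j=0$, $\sigma>0$, and let $B=\cL-D$. Then
\begin{equation}\label{eq:B}
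B\Pi=0,\qquad \tfrac23\cL\leq B\leq2\cL\quad\text{on the range of }1-\Pi .
\end{equation}
Since $m^2/(4y)\leq\cL+mD\leq(m+1)\cL$, and continuous equivariant functions vanish at $z=0$,
\begin{equation}\label{eq:axis}
\|y^{-1/2}u\|_2\lesssim\|u\|_{\dot H^1},\qquad |u|\lesssim\min(1,y^{1/4})\|u\|_{H^3}.
\end{equation}

In the frame defined by $u(t,z,s)=\tilde u(t,z,s+t)$, the operator $\cL$ in \eqref{eq:H} is replaced by $B$. If $\mu=-1$, we also apply the map $u(s+iy)\mapsto\bar u(-s+iy)$. It is an antilinear isometry of each $H^\nu$ and commutes with $B$ and $\cN$. It is therefore enough to study
\begin{equation}\label{eq:frame}
i\partial_tu+\mu Bu=\cN(u).
\end{equation}

\subsection{Weighted Bergman spaces}

The range $\mathcal A$ of $\Pi$ consists of the functions $y^{m/2}F(\zeta)$ in $L^2$ with $F$ holomorphic. For some $c_\Pi>0$ (see \cite{BB}),
\begin{equation}\label{eq:kernel}
\Pi G(\zeta)=c_\Pi\int_{\C_+}\frac{(yy')^{m/2}}{(-i(\zeta-\bar\zeta'))^{m+2}}\,G(\zeta') .
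\end{equation}
Let $|\Pi|$ be the operator whose kernel is the modulus of this one. On $\mathcal A$ we set
\[
\langle u,v\rangle=(Du,v),\qquad\|u\|^2=\langle u,u\rangle,
\]
and we denote by $\mathcal H$ the completion for this norm. Finally, let
\[
\omega(\zeta)=y^{m/2-1}|\zeta+i|^{-m},
\]
and let $\mathcal A_\omega$ be the Banach space of $u\in\mathcal A$ such that $u/\omega$ is bounded.

\begin{lem}\label{lem:bergman}
Let $|a|<m/2$ and $1\leq p\leq\infty$. Then $\|y^a|\Pi|G\|_p\lesssim\|y^aG\|_p$ and $|\Pi|\omega\lesssim\omega$. For $u\in\mathcal A$ we have $\|D^au\|_2=c_a\|y^{-a}u\|_2$ and $|u|\lesssim y^{-1/2}\|u\|$. Consequently,
\begin{equation}\label{eq:basic}
\|D^{a-1/2}\Pi G\|\lesssim\|y^{-a}G\|_2 .
\end{equation}
\end{lem}

\begin{proof}
Integration in $s'$ shows that $|\Pi|y^a$ is a finite multiple of $y^a$. This gives the case $p=\infty$. The case $p=1$ follows by symmetry, and the others by interpolation.

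To bound $|\Pi|\omega(\zeta)$, split the integral. The region $|\zeta'+i|\geq|\zeta+i|/2$ contributes at most $C|\zeta+i|^{-m}|\Pi|y^{m/2-1}\lesssim\omega$. In the other region, $|\zeta-\bar\zeta'|\geq|\zeta+i|/2$ and the integral of $y'^{m-1}|\zeta'+i|^{-m}$ is $O(|\zeta+i|)$. Its contribution is thus $O(y^{m/2}|\zeta+i|^{-m-1})=O(\omega)$.

The statements on $\mathcal A$ follow from the Paley--Wiener representation $u=y^{m/2}\int_0^\infty e^{i\sigma\zeta}f(\sigma)\,d\sigma$, by the Plancherel formula and the Cauchy--Schwarz inequality.
\end{proof}

\section{An unstable pair of traveling waves in the limiting equation}\label{sec:pair}

\subsection{Traveling waves}\label{sub:waves}

Let $q_0=c\,y^{m/2}(1-i\zeta)^{-m-1}$. We choose $c>0$ and the normalization of the measure so that $\|q_0\|=\|q_0\|_4=1$. For $P,\lambda>0$ and $\theta,x\in\R$, set
\[
q=q_{P,\lambda,\theta,x}=\sqrt{P/\lambda}\;e^{i\theta}q_0\Big(\frac{\zeta-x}{\lambda}\Big).
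\]
The Paley--Wiener density of $q$ is a fixed positive multiple of $\sqrt Pe^{i\theta}\lambda^{(m+1)/2}\sigma^me^{-(\lambda+ix)\sigma}$. For two such functions and $\Lambda=\lambda_1+\lambda_2+i(x_2-x_1)$, it follows that
\begin{equation}\label{eq:overlap}
\begin{gathered}
\langle q_2,q_1\rangle=\sqrt{P_1P_2}\,e^{i(\theta_2-\theta_1)}(4\lambda_1\lambda_2)^{\frac{m+1}2}\Lambda^{-m-1},\\
\langle q_2,Dq_1\rangle=\frac{m+1}{\Lambda}\langle q_2,q_1\rangle,\qquad (q_2,q_1)=\frac{\Lambda}{m}\langle q_2,q_1\rangle .
\end{gathered}
\end{equation}
The tangent space to this family at $q$ is $\mathcal T_q=\C q+\C Dq$. Let $\pi_q$ be the $L^2$-orthogonal projector onto $\mathcal T_q$. The operator $K_qv=D^{-1}\Pi(|q|^2v)$ is bounded and self-adjoint on $\mathcal H$.

\begin{lem}\label{lem:wave}
We have $\Pi\cN(q)=PDq$ and
\[
\Pi\cN'(q)v=2DK_qv+\overline{\langle v,q\rangle}Dq,\qquad K_qq=Pq,\qquad(2K_q-P)Dq=\frac{m+1}{2\lambda}Pq .
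\]
For $P\in[\frac12,2]$, there are $c,C>0$ such that
\[
\langle(P-2K_q)v,v\rangle\geq c\|v\|^2-C|(v,Dq)|^2-C\lambda^{-2}|(v,q)|^2 .
\]
\end{lem}

\begin{proof}
Write $v=qF(\chi)$, where $\chi=\frac{\zeta-x-i\lambda}{\zeta-x+i\lambda}$ runs over the unit disc. Let $\mathsf m_a$ be the probability measure on the disc with density proportional to $(1-|\chi|^2)^a$. Changing variables gives, for $\tilde v=q\tilde F(\chi)$,
\[
\|v\|^2=P\!\int|F|^2d\mathsf m_{m-1},\quad\int|qv|^2=P^2\!\int|F|^2d\mathsf m_{2m},\quad\int\bar q^2v\tilde v=P^2F(0)\tilde F(0).
\]
The last formula shows that $\Pi(q^2\bar v)=\overline{\langle v,q\rangle}Dq$. The first two show that $(q\chi^j)_{j\geq0}$ is an orthogonal basis of eigenvectors of $K_q$, with eigenvalues
\[
P\prod_{0\leq l<j}\frac{m+1+l}{2m+2+l}.
\]
These decrease strictly, and the first two are $P$ and $P/2$. As $Dq=\frac{m+1}{2\lambda}(1-\chi)q$, the identities follow.

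The form $\langle(P-2K_q)v,v\rangle$ controls the components of index $j\geq2$, up to the component $j=0$. The latter is given by $(v,Dq)$. The component $j=1$ is then recovered from $(v,q)$, because $(q\chi,q)=2\lambda P(\frac1m-\frac1{m+1})\neq0$.
\end{proof}

In particular, $q_{P,\lambda,\theta,x+Pt}$ solves $i\partial_tu=\Pi\cN(u)$. For time-dependent parameters, $h=i\partial_tq-PDq$ belongs to $\mathcal T_q$. If $h=a_0q+a_1Dq$, then
\[
\mathbf v:=(\dot P,\dot\lambda/\lambda,\dot\theta,\dot x-P)=\big(2\Im(h,Dq),-\Im a_1/\lambda,-\Re a_0,\Re a_1\big).
\]
We denote by $\cV_q[G]$ the value of $\mathbf v$ corresponding to $h=\pi_qG$.

Take $G=\Pi\cN'(q)v$, and set $I=\langle v,q\rangle$ and $I'=\langle v,Dq\rangle$. Pairing $G$ with $q$ and $Dq$, and using Lemma \ref{lem:wave} and \eqref{eq:overlap}, we find
\begin{equation}\label{eq:system}
\frac{2\lambda}ma_0+a_1=2I+\bar I,\qquad a_0+\frac{m+1}{2\lambda}a_1=I'+\frac{m+1}{\lambda}\Re I .
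\end{equation}
Hence the components of $\cV_q[G]$ satisfy
\begin{equation}\label{eq:response}
\dot P=2P\Im I',\qquad\dot\theta=m\Re\Big(I'-\frac{m+1}{2\lambda}I\Big),\qquad\dot x-P=\Re\big((2-m)I+2\lambda I'\big).
\end{equation}
We shall also use these formulas for $v=\alpha y^{m/2}$, $\alpha\in\C$. This function is the dominated limit of $\alpha y^{m/2}(1-i\zeta/L)^{-m-1}$ as $L\to\infty$. By \eqref{eq:overlap}, the formulas remain valid with
\begin{equation}\label{eq:constant}
I=c_1\alpha\sqrt Pe^{-i\theta}\lambda^{\frac{m+1}2},\qquad I'=0,\qquad\text{where } c_1=\int y^{m/2}\cN(q_0)>0 .
\end{equation}

\subsection{Modulation}

Let $n=(m+1)/4$. For a large parameter $R$, set
\[
\lambda_1^0=1-\frac1R,\qquad\lambda_2^0=\frac1R,\qquad\eps=(4\lambda_1^0\lambda_2^0)^n\sim4^nR^{-n},\qquad T_*=\frac R\eps .
\]
We write $a\preceq b$ if $|a|\leq CR^{C'}b$, where $C$ may depend on $m$ but \emph{$C'$ does not}. Only finitely many exponents $C'$ occur. We fix $m$ so large that they are all less than $n/100$, and then take $R$ large. The notation $o(1)$ refers to $R\to\infty$.

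For $|\beta|\leq\eps^{1/3}$, consider the forced equation
\begin{equation}\label{eq:forced}
\begin{cases}
i\partial_tU=\Pi\cN(U)+f,\qquad|f|\leq\eps^4\omega,\\
U(0)=\varphi_{R,\beta}:=q_{1,\lambda_1^0,0,0}+q_{1,\lambda_2^0,0,\beta}.
\end{cases}
\end{equation}
In this section, a solution is a function $U\in\mathcal C^1([0,T'],\mathcal A_\omega)$ with $T'\leq T_*$.

Let $\mathcal P$ be the set of parameters $\bp=(P_j,\log\lambda_j,\theta_j,x_j)_{j=1,2}$ such that
\[
|P_j-1|+|\log(\lambda_j/\lambda_j^0)|+|\theta_j|\leq\eps^{1/2}.
\]
We denote by $q_j,K_j,\pi_j,h_j,\mathbf v_j$ the corresponding objects, and set $K=K_1+K_2$ and $j'=3-j$.

Let $e_j=|q_j|$. Derivatives of $q_j$ of bounded order, with respect to $s$ or $\bp$, are $\preceq e_j$. We have $e_j\lesssim\lambda_j^{-1/2}(y/\lambda_j)^{m/2}(1+y/\lambda_j)^{-m-1}$ and $\int e_1\,ds\lesssim y^{m/2}(1+y)^{-m}$. Therefore, uniformly in $x_1$ and $x_2$,
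\begin{equation}\label{eq:e1e2}
e_j\preceq1,\qquad\|e_1e_2\|_1+\|e_1e_2\|_\infty\preceq\eps^2 .
\end{equation}

We begin with a linear estimate. Set $\mathfrak o(v)=\sum_j(|(v,q_j)|+|(v,Dq_j)|)$.

\begin{lem}\label{lem:linear}
Let $\bp\in\mathcal C^1([0,T'],\mathcal P)$ satisfy $|P_j-1|\preceq\eps$ and $\|h_j\|\preceq\eps^2$. Let $v,\phi\in\mathcal C^1([0,T'],\mathcal H)$, with $Dv$ and $D\phi$ continuous in $\mathcal H$, satisfy
\[
i\partial_tv=2DKv+D\phi+G,\qquad v(0)=0 .
\]
Then
\[
\sup\|v\|\preceq\sup\big(\mathfrak o(v)+\|\phi\|\big)+\int_0^{T'}\big(\|(i\partial_t-P_1D)\phi\|+\eps\|D\phi\|+\|G\|\big)\,dt .
\]
\end{lem}

\begin{proof}
Let $\Theta_1=\mathbf 1_{D>\sqrt R}$ and $\Theta_2=\mathbf 1_{D\leq\sqrt R}$. For $a\in\{0,1\}$, estimate \eqref{eq:basic} gives the operator bound
\begin{equation}\label{eq:separation}
\|\Theta_jD^aK_j\|\lesssim\big\|(\sqrt Ry)^{(-1)^jn}y^{1-a}e_j^2\big\|_\infty\preceq R^{-n/2}.
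\end{equation}
The Paley--Wiener density of $q_j$ shows that also $\|\Theta_jD^{-a}q_j\|\preceq R^{-n/2}$.

Set $\mathbf c=P_1\Theta_2+P_2\Theta_1$ and $\mathbf H=\mathbf c-2K$. Applying Lemma \ref{lem:wave} to $q_j$ and $(1-\Theta_j)v$, and using these bounds, we get
\begin{equation}\label{eq:coercive}
\langle\mathbf Hv,v\rangle\geq c\|v\|^2-CR^2\mathfrak o(v)^2 .
\end{equation}

The equation reads $i\partial_tv=\mathbf cDv-D(\mathbf Hv-\phi)+G$. For $\mathcal F=\langle\mathbf Hv,v\rangle-2\Re\langle v,\phi\rangle$, the middle term does not contribute to $\dot{\mathcal F}$, since $D$ is self-adjoint. Thus
\[
\dot{\mathcal F}=\big\langle(\dot{\mathbf H}+i[\mathbf cD,\mathbf H])v,v\big\rangle+O\big(\|v\|\,\|(i\partial_t-\mathbf cD)\phi\|+(\|v\|+\|\phi\|)\|G\|\big).
\]
Since $\langle K_jv,v\rangle=\int|q_j|^2|v|^2$, the operator $\dot K_j+iP_j[D,K_j]$ has norm $\preceq\eps^2$, and so does $\dot{\mathbf c}$. Up to such errors,
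\[
\dot{\mathbf H}+i[\mathbf cD,\mathbf H]=-2i\sum_j(P_{j'}-P_j)[\Theta_jD,K_j].
\]
By \eqref{eq:separation}, the total norm is $\preceq\eps R^{-n/2}$, hence $o(1/T_*)$. We integrate in time, use $\|\mathbf c-P_1\|\preceq\eps$, and conclude with \eqref{eq:coercive}.
\end{proof}

To describe spatial decay, we introduce the weight
\[
\Omega(\zeta)=\int_{-1}^{2T_*+1}\big(\omega(\zeta-x)+R^{3/2}\omega(R(\zeta-x))\big)\,dx .
\]
The operator $|\Pi|$ commutes with horizontal translations and with dilations, so $|\Pi|\Omega\lesssim\Omega$. Also $\omega\lesssim\Omega\leq R^{C(m)}\omega$, and $e_j\lesssim\Omega$ when $x_j\in[-\frac12,2T_*]$. Integration in $x$ gives
\begin{equation}\label{eq:Omega}
\Omega+T_*^{-1}\int_\R\Omega\,ds\preceq\min\big(1,(Ry)^{m/2-1},y^{-m/2}\big).
\end{equation}

\begin{prop}\label{prop:pair}
Every solution of \eqref{eq:forced} can be written $U=q_1+q_2+r$, with $\bp\in\mathcal C^1([0,T'],\mathcal P)$, $r(0)=0$ and $\mathfrak o(r)=0$, in such a way that
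\[
|P_j-1|+|\log(\lambda_j/\lambda_j^0)|+|\theta_j|\preceq\eps,\qquad\|r\|+\|r\|_\infty\preceq\eps^2,\qquad|U|\preceq\eps^{-1}\Omega .
\]
In particular, $|U|\leq R^{C_*}\omega$ for some $C_*=C_*(m)$.
\end{prop}

\begin{proof}
By the implicit function theorem, the condition $\mathfrak o(r)=0$ determines a $\mathcal C^1$ path $\bp$ as long as $\bp\in\mathcal P$ and
\[
\varrho:=\eps^2+\|r\|+\|r\|_\infty\leq\eps^{9/5}.
\]
We work on such an interval and improve these bounds. Since $\langle r,q_j\rangle=0$, Lemma \ref{lem:wave} gives
\begin{equation}\label{eq:r0}
i\partial_tr+h_1+h_2=2DKr+\sum_j\Pi\cN'(q_j)q_{j'}+\Gamma+f,
\end{equation}
where
\[
\Gamma=\Pi\big[\cN(q_1+q_2+r)-\cN(q_1+q_2)-\cN'(q_1)r-\cN'(q_2)r\big].
\]
The bracket is $O(e_1e_2|r|+(e_1+e_2)|r|^2+|r|^3)$. Thus $\|\Gamma\|\preceq\varrho^2$, by \eqref{eq:basic} and \eqref{eq:e1e2}.

Let $\psi=D^aq_j$ with $a\in\{0,1\}$. Orthogonality gives $(i\partial_tr,\psi)=(r,P_jD\psi+D^ah_j)$. Moreover,
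\[
(2DK_jr,\psi)-(r,P_jD\psi)=\langle r,(2K_j-P_j)\psi\rangle=0,
\]
because $(2K_j-P_j)\psi\in\C q_j$. Pairing \eqref{eq:r0} with $\psi$, we obtain
\begin{multline}\label{eq:gram}
(h_j,\psi)+(h_{j'},\psi)+(r,D^ah_j)\\
=\big(\Pi\cN'(q_j)q_{j'}+f,\psi\big)+\big(\Pi\cN'(q_{j'})q_j+2DK_{j'}r+\Gamma,\psi\big).
\end{multline}
By \eqref{eq:e1e2}, the last two terms on the left are $\preceq\varrho(\|h_1\|+\|h_2\|)$. The two terms on the right are $\preceq\eps^2$ and $\preceq\varrho^2$ respectively. Solving this linear system yields
\begin{equation}\label{eq:h}
h_j=\pi_j\big(\Pi\cN'(q_j)q_{j'}+f\big)+\mathsf e_j(\bp,r,f),\qquad\mathsf e_j\in\mathcal T_{q_j},\quad\|\mathsf e_j\|\preceq\varrho^2 .
\end{equation}
In particular $\|h_j\|+|\mathbf v_j|\preceq\eps^2$. Integration in time proves the bounds on the parameters, and shows that $x_j\in[-\frac12,2T_*]$.

Equation \eqref{eq:r0} now becomes
\begin{equation}\label{eq:r}
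i\partial_tr=2DKr+\Phi(\bp)+\Gamma+(1-\pi_1-\pi_2)f-\mathsf e_1-\mathsf e_2,
\end{equation}
with $\Phi=\sum_j(1-\pi_j)\Pi\cN'(q_j)q_{j'}$. By \eqref{eq:basic} and \eqref{eq:e1e2}, the functions $\Phi$ and $\phi=D^{-1}\Phi$ have norm $\preceq\eps^2$, and so do their first derivatives in $\bp$. Translation invariance gives $(\partial_{x_1}+\partial_{x_2})\phi=-iD\phi$. As $|\dot x_j-P_1|\preceq\eps$, we deduce that $\|(i\partial_t-P_1D)\phi\|\preceq\eps^3$. Lemma \ref{lem:linear} then gives $\|r\|\preceq\eps^2$.

Next, $|\partial_tU|\leq|\Pi|\,|U|^3+\eps^4\omega$, and
\[
|U|^3\lesssim R(e_1+e_2)+\eps^{18/5}|U| .
\]
Gronwall's lemma for $\|U/\Omega\|_\infty$ gives $|U|\preceq\eps^{-1}\Omega$, hence also $|r|\preceq\eps^{-1}\Omega$. For $y\leq R^{-3}$, estimate \eqref{eq:Omega} then yields $|r|\preceq\eps^3$. For $y\geq R^{-3}$, we use $|r|\lesssim y^{-1/2}\|r\|$. Therefore $\|r\|_\infty\preceq\eps^2$, which closes the continuity argument.
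\end{proof}

\subsection{Splitting of the pair}

From now on we use the slow time $\tau=\eps t\leq R$, and primes on functions of time denote $d/d\tau$. Set
\[
X=x_2-x_1,\qquad Y=\frac{P_2-P_1}\eps,\qquad W(X)=4\Re(1+iX)^{-m-1}.
\]
By \eqref{eq:h} and Proposition \ref{prop:pair}, $\mathbf v_j-\cV_{q_j}[\Pi\cN'(q_j)q_{j'}]\preceq\eps^4$. Formulas \eqref{eq:overlap} and \eqref{eq:response} then give
\begin{equation}\label{eq:newton}
X'=Y+O(\eps^{9/10}),\qquad Y'=-\partial_XW(X)+O(\eps^{9/10}),\qquad(X,Y)(0)=(\beta,0).
\end{equation}
The potential satisfies $W(0)-W(X)\gtrsim\min(1,X^2)$, and
\[
\gamma^2:=-\partial_X^2W(0)=4(m+1)(m+2),\qquad\gamma>0 .
\]

We say that the pair \emph{splits} at the first slow time $\tau_e$ for which $|X|=\eps^{1/4}$, if there is one. The far field of the pair will be governed by the moment
\[
\cM(\tau)=\int y^{m/2}\cN(U).
\]
We set $\cM_0=c_1(\lambda_1^0)^{(m+1)/2}$.

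\begin{lem}\label{lem:split}
\begin{enumerate}
\item There is no splitting for $\tau\leq1$. Before splitting, $|Y|\lesssim\eps^{1/4}$. After splitting, $|X|$ increases, and $|X|\geq1$ for $\tau\geq\tau_e+C\log R$.
\item If $\beta=\pm\eps^{1/3}$, then $\pm X>0$ at all times, and the pair cannot remain unsplit beyond $\tau=C\log R$.
\item As long as the pair has not split,
\[
\cM/\cM_0=1+i\tfrac{m(m+1)}2\,\eps\tau\,(1+o(1))+O(\eps).
\]
If it splits at $\tau_e$, then $\cM/\cM_0=1+O(\eps(\tau_e+\log R))$ at all times.
\end{enumerate}
\end{lem}

\begin{proof}
Since $|Y|\preceq1$, system \eqref{eq:newton} implies
\[
\tfrac12Y^2+W(X)=W(\beta)+O(\eps^{4/5}),\qquad W(0)-W(\beta)\lesssim\eps^{2/3}.
\]
Hence $|Y|\lesssim\eps^{1/4}$ when $|X|\leq\eps^{1/4}$, and $|Y|\gtrsim\min(1,|X|)$ when $|X|\geq\eps^{1/4}$. In the second region $X'$ cannot vanish. So after $\tau_e$ we have
\begin{equation}\label{eq:escape}
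|X|'\gtrsim\min(1,|X|).
\end{equation}
Gronwall's lemma gives $|X|\lesssim\eps^{1/3}$ for $\tau\leq1$. This proves the first point.

If $|\beta|=\eps^{1/3}$, the energy relation prevents $X$ from vanishing. Before splitting, $(X+Y/\gamma)'=\gamma(X+Y/\gamma)+O(\eps^{1/2})$. Therefore $\eps^{1/3}e^{\gamma\tau}\lesssim\eps^{1/4}$, which proves the second point.

For the third point, note that
\[
|\cN(U)-\cN(q_1)|\lesssim e_1^2(e_2+|r|)+e_2^3+|r|^3 .
\]
Against $y^{m/2}$, all terms but the last have integral $\preceq\eps^2$. For the last one, \eqref{eq:Omega} gives
\[
\int y^{m/2}|r|^3\preceq\|r\|_\infty^{19/10}\eps^{-11/10}\int y^{m/2}\Omega^{11/10}\preceq\eps^{17/10}.
\]
Thus $\cM=c_1P_1^{3/2}\lambda_1^{(m+1)/2}e^{i\theta_1}+O(\eps)$.

We now apply \eqref{eq:system} and \eqref{eq:response} with $q=q_1$ and $v=q_2$. Before splitting, $I=\eps^2(1+o(1))$ and $I'=(m+1)\eps^2(1+o(1))$. So $\dot\theta_1=\frac{m(m+1)}2\eps^2(1+o(1))$, while $\dot P_1$ and $\dot\lambda_1$ are $o(\eps^2)$. This gives the first formula. At all times, $|\mathbf v_1|\lesssim\eps^2(1+X^2)^{-1}+\eps^3$. By \eqref{eq:escape}, $\int(1+X^2)^{-1}d\tau\lesssim\tau_e+\log R$, and the second formula follows.
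\end{proof}

\subsection{Sensitivity to an external field}

For two solutions labeled by $\pm$, we write $\delta a=a^+-a^-$.

\begin{prop}\label{prop:sens}
There are $c_0,C>0$ such that the following holds. Let $(U^\pm,f^\pm)$ solve \eqref{eq:forced} with the same $\beta$, and assume that neither pair splits for $\tau\leq\tau_1$. Suppose that, on this interval and for some $\eta>0$,
\begin{gather*}
\delta f=\Pi\cN'(U^-)(\alpha(\tau)y^{m/2})+E,\\
|\alpha|+|\alpha'|\leq R^3\eps\eta,\qquad\|E\|\leq\eps^3(\|\delta U\|+\eta),
\end{gather*}
where $\alpha$ is of class $\mathcal C^1$.
\begin{enumerate}
\item If $\alpha=0$ and $\tau_1\leq1$, then $\|\delta U\|\preceq\eta$.
\item If $|\alpha-\eps\eta\tau^2|\leq c_0\eps\eta(1+\tau^2)$, then $\tau_1\leq C(1+|\log\eta|)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let
\[
\Delta=\sum_j\big(\eps^{-1}|\delta P_j|+|\delta\log\lambda_j|+|\delta\theta_j|+|\delta x_j|\big).
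\]
A subscript $*$ denotes the supremum over earlier times. Note that $\|\delta U\|\preceq\Delta+\|\delta r\|$. Objects without a sign refer to $U^-$.

\emph{The external field.} Write $\Pi\cN'(U)(\alpha y^{m/2})=S+E_1$ with $S=\Pi\cN'(q_1)(\alpha y^{m/2})$. The coefficients of $\cN'(U)-\cN'(q_1)$ are $O(e_1e_2+e_2^2+e_1|r|+|r|^2)$. After multiplication by $y^{(m-1)/2}$, the first three terms are $\preceq\eps^2$ in $L^2$. The last one is $\preceq\eps$ in $L^2$, because $\|y^{m/2}r\|_\infty\preceq\eps^{-1}$. It also satisfies $\int y^{m/2}|r|^2e_j\preceq\eps^4$. Hence
\begin{equation}\label{eq:field}
\|y^{\frac{m-1}2}|U|^2\|_2\preceq1,\qquad\|E_1\|\preceq\eps|\alpha|,\qquad\|\pi_jE_1\|+\|\pi_2S\|\preceq\eps^2|\alpha| .
\end{equation}

\emph{The remainder.} Each term of $\Gamma$ contains either $r$ and a product bounded by $e_1e_2$, or two factors $r$. Differentiating the definition of $\Gamma$ and the linear system \eqref{eq:gram} with respect to $(\bp,r,f)$, and using $\varrho\preceq\eps^2$, we get
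\begin{equation}\label{eq:lip}
\|\delta\Gamma\|+\|\delta\mathsf e_j\|\preceq\eps^4\Delta+\eps^2(\|\delta r\|+\|\delta f\|).
\end{equation}
We also have
\[
\|D(\delta K)r^+\|+\|\delta\Phi\|+\|(\delta\pi_j)f^+\|+\mathfrak o(\delta r)\preceq\eps^2\Delta .
\]
Subtracting the two equations \eqref{eq:r} gives
\[
i\partial_t\delta r=2DK\delta r+D\phi+G,\qquad D\phi=(1-\pi_1)S,\qquad\|G\|\preceq\eps^2(\Delta+\eta+\|\delta r\|).
\]
The function $\phi$ is real-linear in $\alpha$, depends smoothly on the parameters of $q_1$, and is translated when $x_1$ varies. Thus $\|\phi\|+\|D\phi\|\preceq\eps\eta$ and $\|(i\partial_t-P_1D)\phi\|\preceq\eps^2\eta$. By Lemma \ref{lem:linear},
\begin{equation}\label{eq:dr}
\|\delta r\|_*\preceq\eps(\Delta_*+\eta).
\end{equation}

\emph{The parameters.} From \eqref{eq:h} and \eqref{eq:field}--\eqref{eq:dr},
\begin{equation}\label{eq:dv}
\delta\mathbf v_j-\delta\big(\cV_{q_j}[\Pi\cN'(q_j)q_{j'}]\big)-\mathbf 1_{j=1}\cV_{q_1}[S]\preceq\eps^3(\Delta_*+\eta).
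\end{equation}
The second term is $\preceq\eps^2\Delta$. The third is $\preceq\eps\eta$, and its $P$-component vanishes by \eqref{eq:response} and \eqref{eq:constant}. Let
\[
\xi=X-\frac{\theta_2-\theta_1}{m+2}.
\]
By \eqref{eq:overlap}, $\eps^{-2}\Im\langle q_2,Dq_1\rangle$ is a function of $(P_j,\log\lambda_j,\theta_j,X)$ with bounded derivatives. At the point $P_j=1$, $\lambda_j=\lambda_j^0$, $\theta_j=X=0$, it vanishes and its differential is $-(m+1)(m+2)\,d\xi$. Both solutions stay within $O(\eps^{1/4})$ of this point. Therefore \eqref{eq:dv} gives
\begin{gather*}
\eps^{-1}\delta P_j'-(-1)^j\tfrac{\gamma^2}2\,\delta\xi\preceq\eps^{1/4}(\Delta_*+\eta),\\
|(\delta\log\lambda_j)'|+|\delta\theta_j'|+|\delta x_j'-\eps^{-1}\delta P_j|\preceq\eps\Delta_*+\eta .
\end{gather*}
Let $\mathsf z=|\delta\xi|+|\delta Y|$. Integrating over $\tau\leq R$, we find $\Delta_*\preceq\mathsf z_*+\eta$, and then $\|\delta U\|\preceq\mathsf z_*+\eta$.

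It remains to compute the contribution of $S$ to $\xi$. By \eqref{eq:response} and \eqref{eq:constant}, it is $c_2\Re\alpha+O(\eps^{1/2}|\alpha|)$, where
\[
c_2=\cM_0\Big(m-2-\frac{m(m+1)}{2\lambda_1^0(m+2)}\Big)\underset{R\to\infty}{\longrightarrow}c_1\frac{m^2-m-8}{2(m+2)}>0 .
\]
We arrive at the system
\begin{align*}
\delta\xi'&=\delta Y+c_2\eps^{-1}\Re\alpha+O(\eps^{1/5}(\mathsf z_*+\eta)),\\
\delta Y'&=\gamma^2\delta\xi+O(\eps^{1/5}(\mathsf z_*+\eta)),
\end{align*}
with zero initial data. In both cases of the statement, Duhamel's formula gives $\mathsf z_*\lesssim\eta e^{\gamma\tau}$. This proves the first point. In the second case, it follows that
\[
e^{-\gamma\tau}\Big(\delta\xi+\frac{\delta Y}\gamma\Big)=\frac{c_2}\eps\int_0^\tau e^{-\gamma\tilde\tau}\Re\alpha\,d\tilde\tau+O(\eps^{1/6}\eta).
\]
If $c_0$ is small, the right-hand side is $\gtrsim\eta$ for $\tau\geq1$. Since $\mathsf z\leq1$ before splitting, the bound on $\tau_1$ follows.
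\end{proof}

\section{Non-uniqueness in the Schrödinger equation}\label{sec:chain}

The integer $m$ is now fixed, and exponents in expressions such as $R^C$ may depend on it. All functions on $\heis$ are $m$-equivariant.

\subsection{Smoothing outside the lowest level}

The component $w=(1-\Pi)u$ is more regular than $u$.

\begin{lem}\label{lem:w}
For every $M\geq1$ there are $T_M,C_M>0$ such that the following holds. Let $u$ be a smooth solution of \eqref{eq:frame} on $[0,T']$, $T'\leq T_M$, with $\sup\|u\|_{H^{5/3}}\leq M$ and $\|w(0)\|_{H^3}\leq M$. Then
\[
\|w(t)\|_{H^3}\leq C_M,\qquad\|w(t)\|_{H^{5/3}}\leq\|w(0)\|_{H^{5/3}}+C_Mt^{2/3}.
\]
\end{lem}

\begin{proof}
Constants may depend on $M$. Let $h=1+\|\partial_tw\|_{\dot H^1}$. By \eqref{eq:N}, $\cN(u)$ and $\partial_t\Pi u$ are bounded in $H^1$. The equation for $w$ and \eqref{eq:B} give $h(0)\lesssim1$ and $\|w\|_{\dot H^3}\lesssim h$. By interpolation, $\|w\|_{\dot H^2}\lesssim h^{1/2}$. Therefore $\|\partial_tu\|_2\lesssim h^{1/2}$ and $\|\partial_tu\|_4\lesssim h$.

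The function $v=\partial_tu$ solves $i\partial_tv+\mu Bv=\cN'(u)v$, so
\[
\Big|\frac d{dt}\big(\mu(Bv,v)-\Re(\cN'(u)v,v)\big)\Big|\lesssim\int|u||v|^3\lesssim h^3 .
\]
Here $(Bv,v)$ is equivalent to $\|\partial_tw\|_{\dot H^1}^2$, and $\int|uv|^2\leq\|u\|_8^2\|v\|_2\|v\|_4\lesssim h^{3/2}$. Hence $h^2\lesssim1+\int_0^th^3$, and $h$ is bounded for a time depending only on $M$. This gives the first estimate.

Duhamel's formula gives $\|w(t)-e^{i\mu tB}w(0)\|_{H^1}\lesssim t$. Interpolating with $H^3$ gives the second estimate.
\end{proof}

\subsection{Construction of approximate solutions}

For large integers $k$, set
\[
R_k=e^{k^2},\qquad\ell_k=e^{-k^4},\qquad d_k=\ell_k^{-\frac1{10m}},\qquad s_k=d_k\ell_k,\qquad A_k^2=\frac{R_k}{\eps_k},
\]
where $\eps_k$ corresponds to $R=R_k$. The $k$-th pair has width $\ell_k$ and position $s_k$, and is rescaled in amplitude by $A_k=e^{O(k^2)}$. It lies in the half-disc
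\[
\cB_k=\{\zeta\in\C_+:|\zeta-s_k|\leq s_k/2\}.
\]
These sets are disjoint. In the variable $\zeta_k=(\zeta-s_k)/\ell_k$, whose imaginary part is $y_k=y/\ell_k$, the set $\cB_k$ becomes $\cB=\{|\zeta_k|\leq d_k/2\}$.

Given $k_0\leq J$ and numbers $|\beta_k|\leq\eps_k^{1/3}$, let $u$ be the smooth solution of \eqref{eq:frame} with
\begin{equation}\label{eq:data}
u(0)=g+\sum_{k=k_0}^Ji^{-mk}A_k\,\varphi_{R_k,\beta_k}(\zeta_k).
\end{equation}
We define $u_k$ as the solution of
\begin{equation}\label{eq:uk}
i\partial_tu_k=\Pi\big(\mathbf 1_{\cB_k}[\cN(u_k)+\cN'(u_k)(u-u_k)]\big)
\end{equation}
whose initial value is the $k$-th term of the sum in \eqref{eq:data}. Write
\[
u_k(t,\zeta)=i^{-mk}A_kU_k(A_k^2t,\zeta_k),\qquad(u-u_k)(t,\zeta)=i^{-mk}A_kV_k(A_k^2t,\zeta_k).
\]
Since $u$ is bounded, \eqref{eq:uk} is an ordinary differential equation for $U_k$ in $\mathcal A_\omega$, by Lemma \ref{lem:bergman}. It has the form \eqref{eq:forced} with
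\begin{equation}\label{eq:fk}
f_k=\Pi\big(\mathbf 1_{\cB}\,\cN'(U_k)V_k-\mathbf 1_{\cB^c}\,\cN(U_k)\big).
\end{equation}
The slow time of the $k$-th pair is $\tau=R_kt$. Finally, set
\[
b=u-\sum_ku_k,\qquad\varpi=\min(1,y^{1/8}).
\]

\begin{prop}\label{prop:uniform}
There is $T\in(0,1]$, depending only on $g$ and $m$, such that the following holds for $k_0$ large, uniformly in $J$ and $(\beta_k)$. The functions $u$ and $u_k$ exist on $[0,T]$, and $u$ is bounded in $H^\nu$ for each $\nu<2$. Moreover $|b|\lesssim\varpi$ and, in the rescaled variables,
\begin{equation}\label{eq:bounds}
\begin{gathered}
|U_k|\leq R_k^{C_*}\omega,\qquad|f_k|\leq R_k^Cd_k^{-m}\omega,\\
|V_k|\leq d_k^{-m}(y^{m/2-1}+y^{1/8})\quad\text{on }\cB .
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Let $M=2\|g\|_{H^3}+2$. Under the hypotheses of Lemma \ref{lem:w}, estimate \eqref{eq:axis} provides $M_1$ such that $|w|+|\Pi g|\leq M_1\varpi$. We work on an interval where
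\[
\|u\|_{H^{5/3}}\leq M,\qquad|b|\leq4M_1\varpi,\qquad|U_k|\leq2R_k^{C_*}\omega,
\]
and improve these three bounds. Constants may depend on $M$ and $M_1$.

\emph{Tails.} Outside $\cB_j$ we have
\[
|u_j|\leq\mathsf t_j:=R_j^C\ell_j^{m/2+1}y^{m/2-1}(s_j+|\zeta|)^{-m}.
\]
Since $d_j^{-m/2}=\ell_j^{1/20}$,
\[
\mathsf t_j\leq R_j^Cd_j^{-m/2-1}\min(1,y/s_j)\leq R_j^Cd_j^{-1}\min(1,y^{1/20}).
\]
Hence $(\sum_j\mathsf t_j)^3\leq\varpi$. On $\cB_k$, the ratio of $\mathsf t_j$ to $d_k^{-m}y_k^{m/2-1}$ is at most $R_j^C(\ell_j/\ell_k)^{m/2+1}$ for $j>k$, and at most $R_j^C(\ell_k/\ell_j)^{m/2-2}$ for $j<k$. Therefore
\begin{equation}\label{eq:tails}
\sum_{j\neq k}\mathsf t_j\leq d_k^{-m}y_k^{m/2-1}\quad\text{on }\cB_k .
\end{equation}

\emph{The pairs.} We have $u-u_k=b+\sum_{j\neq k}u_j$ and $\ell_k^{1/8}\ll\ell_k^{1/10}=d_k^{-m}$. So \eqref{eq:tails} gives the bound on $V_k$. Then $\omega|V_k|\lesssim d_k^{-m}$ on $\cB$, and $\omega^2\lesssim d_k^{-m}$ on $\cB^c$. By Lemma \ref{lem:bergman}, $|f_k|\leq R_k^Cd_k^{-m}\omega\leq\eps_k^4\omega$. Proposition \ref{prop:pair} now improves the bound on $U_k$.

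\emph{The background.} Write $b=w+u_*$ with $u_*=\Pi u-\sum_ku_k$. Then $u_*(0)=\Pi g$ and $i\partial_tu_*=\Pi F$, where $F$ is $\cN(u)$ minus the truncated brackets in \eqref{eq:uk}. We have
\[
|F|\lesssim\Big(|b|+\sum_j\mathsf t_j\Big)^3+\sum_k\mathbf 1_{\cB_k}|u_k|\big(|b|^2+d_k^{-2m}y_k^{m-2}\big).
\]
On $\cB_k$, we have $|u_k||b|\leq R_k^C\ell_k^{1/8}$. As $y_k\leq d_k$ there, we also have
\[
|u_k|d_k^{-2m}y_k^{m-2}\leq R_k^Cd_k^{-3m/2}\min(1,y_k)\leq R_k^C\ell_k^{\frac3{20}-\frac18}y^{1/8}.
\]
Thus $|F|\lesssim\varpi$. Lemma \ref{lem:bergman} shows that $|\Pi|\varpi\lesssim\varpi$. Consequently $|b|\leq(M_1+CT)\varpi\leq2M_1\varpi$ for $T$ small.

\emph{Sobolev norms.} Let $1\leq\nu<2$. By scaling,
\[
\|u_k\|_{H^\nu}+\|y^{-\nu/6}u_k\|_6^3\leq R_k^C\ell_k^{1-\nu/2}.
\]
The sum over $k$ of the right-hand side, and of its cube root, tends to $0$ as $k_0\to\infty$. By \eqref{eq:axis}, $\|y^{-\nu/2}|w|^3\|_2\lesssim\|y^{-1/2}w\|_2\lesssim1$. Since $u_*$ is bounded, $\|y^{-\nu/2}|u_*|^3\|_2\lesssim\|u_*\|_{\dot H^\nu}$. Lemma \ref{lem:bergman} and \eqref{eq:N} therefore give
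\[
\|\partial_t\Pi u\|_{H^\nu}=\|\Pi\cN(u)\|_{H^\nu}\leq C_\nu(1+\|\Pi u\|_{H^\nu}).
\]
For $\nu=5/3$, this and Lemma \ref{lem:w} improve the bound on $\|u\|_{H^{5/3}}$ when $T$ is small. For the other exponents, Gronwall's lemma gives uniform bounds on the same interval.

For fixed $J$, the function $u$ stays bounded and each $U_k$ stays bounded in $\mathcal A_\omega$. They therefore extend to $[0,T]$.
\end{proof}

The results of Section \ref{sec:pair} thus apply to every pair. Let $X_k(t)$ be the relative position in the $k$-th pair. The functions $u$, $U_k$ and the modulation parameters depend continuously on $(\beta_k)$, and hence so does $X_k(T)$.

By Lemma \ref{lem:split}, $\pm X_k(T)>0$ when $\beta_k=\pm\eps_k^{1/3}$. The Poincaré--Miranda theorem provides parameters $(\beta_k^-)$ such that $X_k(T)=0$ for all $k\in[k_0,J]$. We call $u^-$ the corresponding solution. Since $|X_k|$ increases after splitting, \emph{no pair of $u^-$ splits on $[0,T]$}.

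Let $u^+$ be the solution with the same parameters, except that $\beta_J^+=\eps_J^{1/3}$.

\subsection{Propagation of the splitting}

We increase $k_0$ so that $2k^5/R_k\leq T$ for all $k\geq k_0$.

\begin{prop}\label{prop:domino}
For $k_0$ large and every $k\in[k_0,J]$, the $k$-th pair of $u^+$ splits at a slow time $\tau\leq k^5$. Moreover, there is $\kappa_k>0$, independent of $J$, such that
\begin{equation}\label{eq:apart}
\|u^+(t)-u^-(t)\|_{L^2(\cB_k)}\geq\kappa_k\qquad\text{for }2k^5/R_k\leq t\leq T .
\end{equation}
\end{prop}

\begin{proof}
We argue by descending induction. The case $k=J$ follows from Lemma \ref{lem:split}. Assume that the first statement holds for $k+1$ and fails for $k$. We shall apply Proposition \ref{prop:sens} to $U_k^\pm$ with $\tau_1=k^5$, so we restrict to $t\leq k^5/R_k$. Set
\[
\rho=\frac{\ell_{k+1}}{\ell_k}=e^{-4k^3+O(k^2)},\qquad\eta_0=\rho^{m/2+2}d_k^{-m-2}.
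\]
A quantity will be called \emph{negligible} if it is $O(e^{-ck^3}\eta_0)$ for some $c>0$. This property survives multiplication by $R_k^C$.

We compute $\delta V_k$ on $\cB$, using $u-u_k=b+\sum_{j\neq k}u_j$. The contribution of $\delta b$ is $O(\ell_k^{1/8}y_k^{1/8})$. Its coefficient is negligible, because $\frac{m+2}{10m}<\frac18$.

Let $G_j=\mathbf 1_{\cB}[\cN(U_j)+\cN'(U_j)V_j]$, in the variables of the $j$-th pair. By \eqref{eq:bounds},
\begin{equation}\label{eq:G}
\|y^{m/2}G_j\|_1\leq R_j^C,\qquad\|y^{m/2}(G_j-\cN(U_j))\|_1\leq R_j^Cd_j^{-m}.
\end{equation}
For $j\neq k$ and $\zeta\in\cB_k$, equations \eqref{eq:kernel} and \eqref{eq:uk} give
\begin{multline}\label{eq:far}
\delta u_j(t,\zeta)-\delta u_j(0,\zeta)\\
=-ic_\Pi\,i^{-mj}A_j^3\ell_j^{m/2+2}y^{m/2}\int_0^t\!\!\int_{\cB}\frac{y'^{m/2}\,\delta G_j(A_j^2t',\zeta')}{(-i(\zeta-s_j-\ell_j\bar\zeta'))^{m+2}}\,dt' .
\end{multline}
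Here $|\zeta-s_j-\ell_j\bar\zeta'|\geq\frac14\max(s_j,s_k)$. So \eqref{eq:far} contributes to $\delta V_k$ at most $R_j^C\varkappa_j\,y_k^{m/2}\sup\|y^{m/2}\delta G_j\|_1$, where
\[
\varkappa_j=d_k^{-m-2}\times
\begin{cases}(\ell_j/\ell_k)^{m/2+2}&\text{if }j>k,\\(\ell_k/\ell_j)^{m/2-\frac{m+2}{10m}}&\text{if }j<k.\end{cases}
\]

\emph{Distant pairs.} The sum of $R_j^C\varkappa_j$ over $j\geq k+2$ is negligible. So is the sum over $j\leq k-2$, since $\ell_k/\ell_{k-2}=\rho^{2+o(1)}$.

\emph{The pair $k-1$.} Its slow time satisfies $R_{k-1}t\leq1$, and its initial data are the same in both solutions. We apply the first point of Proposition \ref{prop:sens}, with $E=\delta f_{k-1}$ bounded by \eqref{eq:bounds}. This gives $\|\delta U_{k-1}\|\leq R_k^Cd_{k-1}^{-m}$. By \eqref{eq:G},
\[
\|y^{m/2}\delta G_{k-1}\|_1\leq R_k^C\big(\|\delta U_{k-1}\|+d_{k-1}^{-m}\big)\leq R_k^Cd_{k-1}^{-m}.
\]
This contribution is negligible as well.

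\emph{The pair $k+1$.} In \eqref{eq:far}, we have
\[
\zeta-s_{k+1}-\ell_{k+1}\bar\zeta'=s_k\big(1+O(|\zeta_k|/d_k+\rho^{1/2})\big).
\]
Using \eqref{eq:G} again, we see that the contribution is $\alpha y_k^{m/2}$, up to a negligible multiple of $y_k^{m/2}(1+|\zeta_k|)$, where
\[
\alpha=ic_\Pi\frac{A_{k+1}^3}{A_k}\,\eta_0\int_0^t\delta\cM_{k+1}(R_{k+1}t')\,dt' .
\]
The factors $i^{-mk}$ in \eqref{eq:data} were chosen to produce this phase. The pair $k+1$ never splits in $u^-$, and it splits in $u^+$ by the slow time $(k+1)^5$. So Lemma \ref{lem:split} gives
\[
\delta\cM_{k+1}(R_{k+1}t)=-i\cM_0\tfrac{m(m+1)}2\,\eps_{k+1}\big(R_{k+1}t\,(1+o(1))+O(k^5)\big),
\]
with $\cM_0$ taken at $R=R_{k+1}$. Since $R_{k+1}/R_k=e^{2k+1}\gg k^5$, we obtain, in the slow time $\tau=R_kt$,
\[
\alpha=\eps_k\eta\big(\tau^2+o(1)(1+\tau^2)\big),\qquad|\alpha'|\lesssim\eps_k\eta(1+\tau),
\]
where $\eta$ is defined by
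\[
\eps_k\eta=c_\Pi\cM_0\frac{m(m+1)}4\,\frac{A_{k+1}}{A_k}\Big(\frac{R_{k+1}}{R_k}\Big)^2\eta_0 .
\]
In particular $\eta\geq\eta_0$ and $|\log\eta|\lesssim k^4$.

\emph{The initial difference.} Only $\delta u_J(0)$ is nonzero. It comes from translating the narrow wave by $O(\eps_J^{1/3})$. Hence
\[
|\delta U_J(0,\zeta)|\lesssim\eps_J^{7/3}y^{m/2}|\zeta|^{-m-2}\qquad\text{for }|\zeta|\geq1 .
\]
Its contribution to $\delta V_k$ is $O(\eps_J^{7/3}A_JA_k^{-1}\varkappa_Jy_k^{m/2})$. The coefficient is negligible if $J\geq k+2$, and is $O(\eps_k^{10/3}\eta)$ if $J=k+1$.

\emph{Conclusion of the induction.} We have shown that on $\cB$, in the variables of the $k$-th pair,
\[
|\delta V_k-\alpha y^{m/2}|\lesssim\eps_k^{10/3}\eta\,y^{m/2}+e^{-ck^3}\eta\big(y^{1/8}+y^{m/2}(1+|\zeta|)\big).
\]
By \eqref{eq:fk}, $\delta f_k=\Pi\cN'(U_k^-)(\alpha y^{m/2})+E$, where $E$ is the image under $\Pi$ of
\[
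\mathbf 1_{\cB}\big[\cN'(U_k^-)(\delta V_k-\alpha y^{m/2})+(\delta\cN'(U_k))V_k^+\big]-\mathbf 1_{\cB^c}\big[\cN'(U_k^-)(\alpha y^{m/2})+\delta\cN(U_k)\big].
\]
We estimate the four terms with \eqref{eq:basic}. The first gives $o(\eps_k^3\eta)$, by \eqref{eq:field} and \eqref{eq:bounds}. The third gives at most $R_k^Cd_k^{-1}|\alpha|$. The second and fourth give at most $R_k^Cd_k^{-m}\|\delta U_k\|$. Thus $\|E\|\leq\eps_k^3(\|\delta U_k\|+\eta)$. The second point of Proposition \ref{prop:sens} yields $k^5\lesssim k^4$, which is a contradiction for $k_0$ large.

It remains to prove \eqref{eq:apart}. For $\tau\geq2k^5$, we have $|X_k^+|\geq1$ and $|X_k^-|\leq\eps_k^{1/4}$. Hence $|\delta x_j|\geq\frac14$ for one of the two waves of the pair. By \eqref{eq:overlap} and Proposition \ref{prop:pair}, $|(\delta U_k,Dq_j^-)|\gtrsim1$, and so $\|\delta U_k\|_2\gtrsim R_k^{-1/2}$. On the other hand, \eqref{eq:bounds} gives
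\[
\|U_k^\pm\|_{L^2(\cB^c)}+\|V_k^\pm\|_{L^2(\cB)}\leq d_k^{-1}.
\]
Therefore $\|\delta(U_k+V_k)\|_{L^2(\cB)}\gtrsim R_k^{-1/2}$, which is \eqref{eq:apart} after rescaling.
\end{proof}

\subsection{Weak convergence}

We now prove Theorem \ref{thm:main}. Fix $k_0$ so large that the previous results hold and that the sum in \eqref{eq:data} has norm at most $\kappa$ in $H^{\nu_0}$. We write $u_J^\pm$ to show the dependence on $J$.

After a diagonal extraction, each $\beta_k^-$ converges as $J\to\infty$. The $k$-th term in \eqref{eq:data} is bounded in $H^\nu$ by $R_k^C\ell_k^{1-\nu/2}$. So $u_J^-(0)$ converges to some $u_0$ in every $H^\nu$, $\nu<2$. The limit is unchanged if the last parameter $\beta_J$ is modified arbitrarily.

For any such choice of $\beta_J$, Proposition \ref{prop:uniform} bounds the solutions in $L^\infty([0,T],H^\nu)$ for all $\nu<2$. The equation bounds their time derivatives in $L^\infty([0,T],H^{\nu-2})$. The embedding of $H^1$ into $L^2_{\rm loc}$ is compact, so Ascoli's theorem gives a subsequence converging in $\mathcal C([0,T],L^2_{\rm loc})$. By interpolation, it converges in $\mathcal C([0,T],L^p_{\rm loc})$ for every finite $p$.

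The limit $u$ solves \eqref{eq:frame} with initial value $u_0$ and satisfies the same bounds. By interpolation, $u\in\mathcal C([0,T],H^\nu)$ for all $\nu<2$. In particular $\cN(u)\in\mathcal C([0,T],H^1)$ and $\partial_tu\in\mathcal C([0,T],H^{-1})$. Thus Duhamel's formula holds in $H^1$. The three quantities \eqref{eq:laws} are then differentiable in time, and the usual computations, in the duality between $H^1$ and $H^{-1}$, show that they are constant.

Let $u^\pm$ be limits of $u_J^\pm$ along a common subsequence. For $t\in(0,T]$, choose $k\geq k_0$ with $2k^5/R_k\leq t$. Passing to the limit in \eqref{eq:apart} gives $u^+(t)\neq u^-(t)$.

To obtain a continuum of solutions, fix $a\in[0,\kappa_{k_0}]$. As $\beta_J$ moves from $\beta_J^-$ to $\beta_J^+$, the quantity $\|u(T)-u_J^-(T)\|_{L^2(\cB_{k_0})}$ varies continuously from $0$ to at least $\kappa_{k_0}$. Choose $\beta_J$ so that it equals $a$, and extract a further subsequence. The limit $u^a$ has initial value $u_0$ and satisfies
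\[
\|u^a(T)-u^-(T)\|_{L^2(\cB_{k_0})}=a .
\]
These solutions are pairwise distinct.

Returning from \eqref{eq:frame} to \eqref{eq:H} preserves all the properties above. Finally, if $g=0$, the scaling $u\mapsto\lambda u(\lambda^2t,\lambda z,\lambda^2s)$ turns $T$ into any prescribed time. It changes the $H^{\nu_0}$ norm by at most a fixed factor, which we compensate by increasing $k_0$. \qed

\section{Appendix: Uniqueness in $H^2$}

We prove Proposition \ref{prop:uniq} by the argument of Yudovich \cite{Yu}, used for the Szeg\H{o} equation in \cite{GG}.

Let $\Delta_j$ be the spectral projector onto $2^j\leq1+\cL<2^{j+1}$. The embedding $H^3\subset L^\infty$ and scaling give $\|\Delta_ju\|_\infty\lesssim2^j\|\Delta_ju\|_2$. By interpolation and the Cauchy--Schwarz inequality, for $p\geq2$,
\[
\|u\|_p\lesssim\sum_{j\geq0}2^{-2j/p}\,2^j\|\Delta_ju\|_2\lesssim\sqrt p\,\|u\|_{H^2},
\]
with a constant independent of $p$.

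Let $u$ and $v$ be two solutions in $L^\infty([0,T],H^2)$ with the same initial value, and set $h=\|u-v\|_2^2$. By Hölder's inequality and interpolation between $L^2$ and $L^4$,
\[
\dot h\lesssim\big(\|u\|_{2p}^2+\|v\|_{2p}^2\big)\|u-v\|_{\frac{2p}{p-1}}^2\leq Cp\,h^{1-2/p}.
\]
Hence $h(t)\leq(2Ct)^{p/2}$. Letting $p\to\infty$ shows that $h=0$ for $t<1/(2C)$, and we iterate. \qed

\begin{thebibliography}{99}

\bibitem{ABC} D.~Albritton, E.~Brué and M.~Colombo. Non-uniqueness of Leray solutions of the forced Navier--Stokes equations. \emph{Ann. of Math.}, 196:415--455, 2022.

\bibitem{BGX} H.~Bahouri, P.~Gérard and C.-J.~Xu. Espaces de Besov et estimations de Strichartz généralisées sur le groupe de Heisenberg. \emph{J. Anal. Math.}, 82:93--118, 2000.

\bibitem{BB} D.~Békollé, A.~Bonami, G.~Garrigós, C.~Nana, M.~Peloso and F.~Ricci. Lecture notes on Bergman projectors in tube domains over cones: an analytic and geometric viewpoint. \emph{IMHOTEP}, 5.

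\bibitem{Bu} J.~Burbea. Sharp inequalities for holomorphic functions. \emph{Illinois J. Math.}, 31:248--264, 1987.

\bibitem{BGT} N.~Burq, P.~Gérard and N.~Tzvetkov. Bilinear eigenfunction estimates and the nonlinear Schrödinger equation on surfaces. \emph{Invent. Math.}, 159:187--223, 2005.

\bibitem{CDP} A.~Cheskidov, M.~Dai and S.~Palasek. Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier--Stokes equations. arXiv:2511.09556, 2025.

\bibitem{Ch} M.~Christ. Nonuniqueness of weak solutions of the nonlinear Schrödinger equation. arXiv:math/0503366, 2005.

\bibitem{CP} M.~P.~Coiculescu and S.~Palasek. Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data. arXiv:2503.14699, 2025.

\bibitem{CMM} R.~Côte, Y.~Martel and F.~Merle. Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations. \emph{Rev. Mat. Iberoam.}, 27:273--302, 2011.

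\bibitem{CRT} T.~Coulhon, E.~Russ and V.~Tardivel-Nachef. Sobolev algebras on Lie groups and Riemannian manifolds. \emph{Amer. J. Math.}, 123:283--342, 2001.

\bibitem{Fo} G.~B.~Folland. Subelliptic estimates and function spaces on nilpotent Lie groups. \emph{Ark. Mat.}, 13:161--207, 1975.

\bibitem{Ga1} L.~Gassot. On the radially symmetric traveling waves for the Schrödinger equation on the Heisenberg group. arXiv:1904.07010, 2019.

\bibitem{Ga2} L.~Gassot. On the orbital stability of a family of traveling waves for the cubic Schrödinger equation on the Heisenberg group. arXiv:1909.07071, 2019.

\bibitem{GL} L.~Gassot and M.~Latocca. Probabilistic local well-posedness for the Schrödinger equation posed for the Grushin Laplacian. arXiv:2103.03560, 2021.

\bibitem{GG} P.~Gérard and S.~Grellier. The cubic Szeg\H{o} equation. \emph{Ann. Sci. Éc. Norm. Supér.}, 43:761--810, 2010.

\bibitem{GLPR} P.~Gérard, E.~Lenzmann, O.~Pocovnicu and P.~Raphaël. A two-soliton with transient turbulent regime for the cubic half-wave equation on the real line. \emph{Ann. PDE}, 4:7, 2018.

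\bibitem{Lo} E.~N.~Lorenz. The predictability of a flow which possesses many scales of motion. \emph{Tellus}, 21:289--307, 1969.

\bibitem{MMT} Y.~Martel, F.~Merle and T.-P.~Tsai. Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations. \emph{Comm. Math. Phys.}, 231:347--373, 2002.

\bibitem{Pe} Q.~Peng. Sharp non-uniqueness of singular solutions to the one-dimensional periodic cubic nonlinear Schrödinger equation. arXiv:2608.07866, 2026.

\bibitem{TV} T.~Tao and M.~Visan. Stability of energy-critical nonlinear Schrödinger equations in high dimensions. \emph{Electron. J. Differential Equations}, no.~118, 2005.

\bibitem{Vi} M.~Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I. arXiv:1805.09426, 2018.

\bibitem{We} M.~I.~Weinstein. Modulational stability of ground states of nonlinear Schrödinger equations. \emph{SIAM J. Math. Anal.}, 16:472--491, 1985.

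\bibitem{Yu} V.~I.~Yudovich. Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. Mat. Fiz.}, 3:1032--1066, 1963.

\end{thebibliography}
\end{document}
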